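\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newcommand{\qed}{\hfill$\Box$\par\medbreak}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title{Gaussian bounds for heat equations with evolving metrics:\\ the sharp time regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the equation $\partial_tu=\Delta_{g(t)}u$, where the metrics $g(t)$ are measurable in space and uniformly equivalent to a fixed metric satisfying volume doubling and the Poincar\'e inequality. We prove that two-sided Gaussian bounds and the parabolic Harnack inequality hold uniformly over all such families with modulus of continuity $\omega$ in time if and only if $\int_0^1\omega(h)^2h^{-3/2}dh<\infty$. The critical H\"older exponent is therefore $1/4$. For $\rho\,\partial_tu=\dv(A\nabla u)$, with $\rho$ and $A$ H\"older continuous in time of orders $\alpha,\beta>0$, the exact condition is $\alpha+\beta>1/2$.
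\end{abstract}

\section{Introduction}
On a complete Riemannian manifold $(M,g_0)$ with distance $d$ and measure $\mu$, consider the equation
\begin{equation}\label{eq}
\rho(t,x)\,\partial_tu=\dv\big(A(t,x)\nabla u\big),
\end{equation}
where the function $\rho$ and the symmetric matrix $A$ are measurable, bounded and uniformly positive. The main example is the heat equation $\partial_tu=\Delta_{g(t)}u$ of a family of metrics uniformly equivalent to $g_0$. In that case $\rho(t,\cdot)\mu$ is the volume measure of $g(t)$.

We are interested in two properties of (\ref{eq}). The first is the pair of Gaussian bounds for its heat kernel,
\begin{equation}\label{G}
\frac{e^{-Cd(x,y)^2/(t-s)}}{C\,|B(x,\sqrt{t-s})|}\le p(t,x;s,y)\le\frac{C\,e^{-d(x,y)^2/(C(t-s))}}{|B(x,\sqrt{t-s})|},\qquad 0<t-s\le1.
\end{equation}
The second is the Harnack inequality
\begin{equation}\label{H}
\sup_{(t_0-3r^2,\,t_0-2r^2)\times B(x_0,r)}u\ \le\ C\inf_{(t_0-r^2,\,t_0)\times B(x_0,r)}u,\qquad 0<r\le\tfrac12,
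\end{equation}
for non-negative solutions in $Q=(t_0-4r^2,t_0)\times B(x_0,2r)$.

If $\rho$ does not depend on $t$, both properties hold with no regularity of the coefficients. On $\R^n$ this goes back to Nash, Moser \cite{Mo} and Aronson \cite{Ar}. On manifolds, Grigor'yan \cite{Gr} and Saloff-Coste \cite{SC} identified volume doubling and the Poincar\'e inequality as the relevant hypotheses. Sturm \cite{St2,St3} and Lierl and Saloff-Coste \cite{LS} treated time-dependent forms over a fixed measure.

A moving measure changes the picture. Chen and Safonov \cite{CS} showed that, already on $\R$, the constant in (\ref{H}) cannot be bounded in terms of ellipticity alone. Huang and Kumagai \cite{HK} found a similar instability of Gaussian bounds for random walks. The positive results we know of control a full time derivative. For evolving manifolds one assumes bounds on $\partial_tg$ or a differential inequality for it, see \cite{CTY,BY}. Kopfer and Sturm \cite{KS} construct heat kernels on evolving metric measure spaces under Lipschitz dependence on time, and they stress how restrictive this is. On graphs, Dembo, Huang and Zheng \cite{DHZ} assume that the measure increases, or that its logarithm has bounded variation on dyadic time intervals. They raise the problem of a sharp threshold for the oscillation of the measure.

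Here we solve the corresponding threshold problem on manifolds, with the oscillation measured by a modulus of continuity in time and with no regularity in space. For metrics with modulus $\omega$, we prove that (\ref{G}) and (\ref{H}) hold with uniform constants exactly when
\begin{equation}\label{dini}
\int_0^1\frac{\omega(h)^2}{h^{3/2}}\,dh<\infty.
\end{equation}
Thus any H\"older exponent above $1/4$ is enough, and $1/4$ is not. For (\ref{eq}) the regularity can be shared between $\rho$ and $A$: two positive H\"older exponents suffice if and only if their sum exceeds $1/2$. Sufficiency is Theorem \ref{main} and necessity is Theorem \ref{sharp}.

Moser's iteration produces $\partial_t\rho$ at every step, so we proceed differently. We first compare (\ref{eq}), in $L^2$ and at each scale, with the equation in which $\rho$, but not $A$, is frozen. The time regularity of $\dv A\nabla$ is measured in the norm of operators from the form domain to its dual, as in Ouhabaz and Spina \cite{OS}. It is transferred to the solution by a commutator estimate, as in Dier and Zacher \cite{DZ} and Auscher and Egert \cite{AE}, and the gain compensates for the roughness of $\rho$. The comparison survives duality and the exponential weights of Davies \cite{Da}. An iteration of Campanato type then turns it into pointwise estimates in both variables of the kernel. We pass from (\ref{G}) to (\ref{H}) by the method of Fabes and Stroock \cite{FS}.

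The counterexamples rest on the mechanism of \cite{CS}: a travelling wave in the coefficients creates a drift, which is detected by a periodic solution of the adjoint equation. We give an exact formula for superpositions of waves, in which the drifts of all scales add up to a discrete form of (\ref{dini}). Our estimates are first proved for coefficients that are Lipschitz in time, with constants independent of the Lipschitz norm. The last section constructs the heat kernel without this qualitative assumption.

\bigskip\noindent\textbf{Notation.} We write $|B(x,r)|$ for the measure of a ball. Up to the end of Section \ref{s4}, a constant is \emph{structural} if it depends only on the data $C_0,\Lambda,\omega_1,\omega_2$ of Section \ref{s21}. The letters $C,c$ denote positive structural constants.

\section{Background material}
\subsection{The manifold and the coefficients}\label{s21}
We assume that $M$ is complete and connected and that, for every ball $B=B(x,r)$ and every smooth $f$ with mean $f_B$ on $B$,
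$$|B(x,2r)|\le C_0|B(x,r)|,\qquad \int_B|f-f_B|^2d\mu\le C_0r^2\int_B|\nabla f|^2d\mu .$$
This covers $\R^n$, compact manifolds and manifolds of non-negative Ricci curvature. Doubling gives an exponent $D$ such that
\begin{equation}\label{vol}
\frac{|B(x,R)|}{|B(y,r)|}\le C\Big(1+\frac{R+d(x,y)}r\Big)^D,\qquad \int_Me^{-\eps d(x,y)/r}d\mu(y)\le C_\eps|B(x,r)| .
\end{equation}
In particular $x$ may be replaced by $y$ in the volume factors of (\ref{G}).

A \emph{modulus} is a non-decreasing subadditive function $\omega:(0,\infty)\to[0,\infty)$. It satisfies $\omega(\kappa h)\le(1+\kappa)\omega(h)$. Constant functions are allowed. The coefficients $\rho$ and $A$ are real and measurable on $\R\times M$, and $A(t,x)$ is a symmetric endomorphism of $T_xM$. Our hypotheses involve a constant $\Lambda$ and two moduli:
\begin{itemize}
\item[H1)] $\Lambda^{-1}\le\rho\le\Lambda$ and $\Lambda^{-1}\le A\le\Lambda$;
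\item[H2)] $|\rho(t,x)-\rho(s,x)|\le\omega_1(|t-s|)$ and $|A(t,x)-A(s,x)|\le\omega_2(|t-s|)$;
\item[H3)] $\displaystyle\int_0^1\omega_1(h)\Big(\frac{\omega_2(h)}{\sqrt h}+\log\frac eh\Big)\frac{dh}h<\infty$.
\end{itemize}
For $0<\tau\le1$ put
$$\eta(\tau)=\sum_{k\ge0}\omega_1(2^{-k}\tau)\big(1+2^{k/2}\omega_2(2^{-k}\tau)\big),\qquad \Theta(\tau)=\sum_{i\ge0}\eta(2^{-i}\tau).$$
Both functions are non-decreasing. Grouping the terms with $i+k=l$ gives
$$\Theta(\tau)\le C\sum_{l\ge0}\omega_1(2^{-l}\tau)\big(l+1+2^{l/2}\omega_2(2^{-l}\tau)\big).$$
Hence $\Theta(1)<\infty$ by H3), and $\Theta(\tau)\to0$ as $\tau\to0$ by dominated convergence.

\subsection{Solutions and Green operators}
We call the coefficients \emph{regular} if they are also Lipschitz in $t$, uniformly in $x$. Assume this for now. Let $H=L^2(M)$ and $V=W^{1,2}(M)$, and let $\A(t):V\to V'$ be the operator of the form $\int\langle A(t)\nabla u,\nabla v\rangle d\mu$. Set
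$$Lu=\rho\,\partial_tu+\A(t)u,\qquad L^*v=-\partial_t(\rho v)+\A(t)v .$$
A \emph{global solution} of $Lu=0$ or $L^*u=0$ on an interval $I$ is a solution in $H^1_{loc}(I;H)\cap L^2_{loc}(I;V)$. A \emph{local solution} in an open subset of $\R\times M$ is a continuous weak solution with $\partial_tu,\nabla u\in L^2_{loc}$.

We use the following result of \cite[Section 4]{ADLO}. Suppose that a form is the sum of a bounded, coercive, symmetric form on $V$ which is Lipschitz in $t$, and of a measurable form which is bounded on $V\times H$. Let $\widetilde\A(t)$ be its operator, and let $\B(t)$ be strongly measurable, bounded and uniformly positive on $H$. Then for $f\in L^2(0,T;H)$ and $u(0)\in V$ the equation $u'+\B\widetilde\A u=f$ has a unique solution in $H^1(0,T;H)\cap L^2(0,T;V)$. Its norm is controlled by the data, $T$ and the constants in these assumptions.

With $\B=1/\rho$ this applies to $L$ and, after reversing time, to $L^*$. For $f\in L^2(\R;H)$ with bounded support in time, let $Gf$ be the solution of $Lu=f$ which vanishes in the distant past. Let $G^*f$ be the solution of $L^*v=f$ which vanishes in the distant future. The two operators are adjoint for the measure $dt\,d\mu$. If $Lu=0$ and $L^*v=0$, then $\int\rho uv\,d\mu$ is constant in time. For Lipschitz functions $\chi(t)$,
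\begin{equation}\label{cut}
L(\chi u)=\chi Lu+\rho\chi'u,\qquad L^*(\chi v)=\chi L^*v-\rho\chi'v .
\end{equation}

Testing the equation with $u$ and using Gronwall's lemma shows that the propagator $P(t,s):u(s)\mapsto u(t)$ extends boundedly to $H$. For $f\in H$ the function $P(\cdot,s)f$ is continuous from $[s,\infty)$ to $H$, and by (\ref{cut}) it is a global solution on $(s,\infty)$. Testing with the negative part of $u$ shows that $G$ is positive. The bounds in this subsection depend on the Lipschitz norms, and we use them only qualitatively.

\subsection{Equations with a fixed measure}
The next statement is due to Sturm \cite{St2,St3} in this generality; see also \cite{LS}. It is applied with the reference measure $\rho\mu$, for which doubling and the Poincar\'e inequality hold as well.

\begin{teo}\label{fixed}
Assume H1) and suppose that $\rho$ does not depend on $t$. Then $P(t,s)$ has a kernel with respect to $\rho\mu$ which satisfies (\ref{G}). Every solution of $Lz=0$ on $(t-r^2,t]$ is continuous. If $\bar z$ is its quadratic mean over $(t-r^2,t)\times B(x,r)$, then
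$$|z(t,x)|\le C\bar z,\qquad |z(t',y)-z(t,x)|\le C\Big(\frac{\sqrt{t-t'}+d(x,y)}r\Big)^\gamma\bar z$$
for $t-r^2/4\le t'\le t$ and $y\in B(x,r/2)$. Here $C$ and $\gamma>0$ depend only on $C_0$ and $\Lambda$.
\end{teo}
In this situation $L^*$ is the time reversal of an operator of the same type, so the theorem applies to it too.

\section{Freezing the measure in Hilbert spaces}\label{s3}
In the first part of this section $V\subset H$ are separable complex Hilbert spaces, with $V$ dense and $\|u\|_H\le\|u\|_V$. Let $\B$ be self-adjoint on $H$ and let $\A(t):V\to V'$, $t\in\R$, be weakly measurable, with
\begin{equation}\label{coer}
K^{-1}\le\B\le K,\qquad\|\A(t)\|\le K,\qquad {\rm Re}\,\langle\A(t)u,u\rangle\ge K^{-1}\|u\|_V^2 .
\end{equation}
Put $E=H^{1/2}(\R;H)\cap L^2(\R;V)$ and $L_0=\B\partial_t+\A(t)$. We recall a result which goes back to Kaplan \cite{Ka}.

\begin{teo}\label{kap}
The operator $L_0:E\to E'$ is invertible, and $\|L_0^{-1}\|$ is bounded in terms of $K$.
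\end{teo}
Indeed, if $\mathcal H$ is the multiplier $i\,{\rm sign}\,\xi$ in the time variable and $\delta=\delta(K)$ is small, then the form $\langle L_0u,(1+\delta\mathcal H)v\rangle$ is coercive on $E$.

Fix a smooth even $\varphi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $S_0$ and $S_j$, $j\ge1$, be the multipliers in time with symbols $\varphi(\xi)$ and $\varphi(2^{-j}\xi)-\varphi(2^{1-j}\xi)$. Then $S_jS_k=0$ for $|j-k|\ge2$. Fix $\tau\in(0,1]$ and set
$$m_j=\omega_1(2^{-j}\tau),\qquad \sigma_j=\omega_2(2^{-j}\tau)+2^{-j/2},$$
so that $\eta(\tau)=\sum_km_k2^{k/2}\sigma_k$. Writing $\|\cdot\|$ for the norm of $L^2(\R;H)$, define two Banach spaces by
$$\|u\|_X=\|u\|_E+\sup_j\frac{2^{j/2}\|S_ju\|}{\sigma_j},\qquad \|F\|_Y=\|F\|_{H^{-1/2}(\R;H)}+\sup_j\frac{\|S_jF\|}{2^{j/2}\sigma_j}.$$
Since $2^{j/2}\sigma_j\ge1$, we have $H^1(\R;H)\cap L^2(\R;V)\subset X$ and $\|F\|_Y\le C\|F\|$.

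\begin{lem}\label{XY}
Assume (\ref{coer}) and $\|\A(t)-\A(s)\|\le K\omega_2(\tau|t-s|)$. Let $b(t)$ be operators on $H$ with $\|b(t)\|\le\omega_1(\tau)$ and $\|b(t)-b(s)\|\le\omega_1(\tau|t-s|)$. Then for $u\in X$ the series $b\,\partial_tu:=\sum_kb\,S_k\partial_tu$ converges in $H^{-1/2}(\R;H)$, and
$$\|L_0^{-1}F\|_X\le C\|F\|_Y,\qquad\|b\,\partial_tu\|_Y\le C\eta(\tau)\|u\|_X,$$
where $C$ depends only on $K$.
\end{lem}
{\sc Proof.} The convolution kernel $k_j$ of $S_j$ satisfies $\int|k_j(h)|\,\omega(\tau|h|)dh\le C\omega(2^{-j}\tau)$ for every modulus $\omega$. Therefore
\begin{equation}\label{comm}
\|[S_j,\A]\|_{L^2(V)\to L^2(V')}\le C\sigma_j,\qquad\|[S_j,b]\|_{L^2(H)\to L^2(H)}\le Cm_j .
\end{equation}
Let $u=L_0^{-1}F$, so that $\|u\|_E\le C\|F\|_Y$. Since $L_0S_ju=S_jF-[S_j,\A]u$, Theorem \ref{kap} gives
$$2^{j/2}\|S_ju\|\le C\|S_ju\|_E\le C2^{-j/2}\|S_jF\|+C\sigma_j\|u\|_E\le C\sigma_j\|F\|_Y .$$
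This is the first estimate.

For the second one, put $u_k=S_k\partial_tu$, so that $\|u_k\|\le C2^k\|S_ku\|$. If $k\le j-3$, then $S_j(bu_k)=[S_j,b]u_k$. If $k\ge j+3$, then $S_j(bu_k)=S_j[b,S_{k-1}+S_k+S_{k+1}]u_k$. In both cases (\ref{comm}) yields
\begin{equation}\label{far}
\|S_j(bu_k)\|\le Cm_k2^k\|S_ku\|\le Cm_k2^{k/2}\sigma_k\|u\|_X .
\end{equation}
For the remaining $k$ we use $\|b(t)\|\le m_0\le\eta(\tau)$. It follows that
$$\sum_k\|S_j(bu_k)\|\le C\eta(\tau)\Big(\|u\|_X+\sum_{|k-j|\le2}2^k\|S_ku\|\Big).$$
The right side is at most $C\eta(\tau)2^{j/2}\sigma_j\|u\|_X$. After multiplication by $2^{-j/2}$, its $\ell^2$ norm in $j$ is at most $C\eta(\tau)\|u\|_X$, because $u\in H^{1/2}(\R;H)$. These are the two bounds required for the norm of $Y$. The same computation on the tails of the series proves its convergence.\qed

We return to the manifold.

\begin{prop}\label{L2}
Let the coefficients be regular and satisfy H1)--H3). There is a structural $\tau_0\in(0,1]$ with the following property. Let $I$ be an interval of length $\tau\le\tau_0$, let $t_*\in\bar I$, and let $G_0$ be the Green operator of $\rho(t_*,\cdot)\partial_t+\A(t)$. If $\psi$ is real and Lipschitz on $M$ with $|\nabla\psi|\le2/\sqrt\tau$, then
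$$\|e^\psi Gf\|+\|e^\psi G_0f\|\le C\tau\|e^\psi f\|,\qquad\|e^\psi(G-G_0)f\|\le C\tau\eta(\tau)\|e^\psi f\|$$
for $f\in L^2(I\times M)$, all norms being those of $L^2(I\times M)$. The same holds for $G^*$ and $G_0^*$.
\end{prop}
{\sc Proof.} By truncation and Fatou's lemma we may assume that $\psi$ is bounded. The statement for the adjoints then follows by duality, with $-\psi$ in place of $\psi$.

Rescale time so that $I=(0,1)$. Redefine $\rho$ to be $\rho(0,\cdot)$ for $t<0$ and $\rho(1,\cdot)$ for $t>1$, which does not affect $u=Gf$ on $I$. Put $\rho_0=\rho(t_*,\cdot)$, $b=\rho-\rho_0$, $\lambda=4\Lambda^2+1$ and $\|w\|_V^2=\|w\|_2^2+\tau\|\nabla w\|_2^2$. Let $L_0$ be built from $\B=\rho_0$ and the form
$$(w,\phi)\mapsto\tau\int\big\langle A(\nabla w-w\nabla\psi),\nabla\bar\phi+\bar\phi\nabla\psi\big\rangle d\mu+\lambda\int\rho_0w\bar\phi\,d\mu .$$
For $\phi=w$ the two mixed terms have a purely imaginary sum. Hence the hypotheses of Lemma \ref{XY} hold with $K=K(\Lambda)$.

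For $t>1$ the quantity $\int\rho|u|^2d\mu$ decreases. By (\ref{cut}) and the result of \cite{ADLO}, the norms of $u$ in $H^1(k,k+1;H)\cap L^2(k,k+1;V)$ are then bounded in $k$. So $w=e^{\psi-\lambda t}u$ belongs to $H^1(\R;H)\cap L^2(\R;V)\subset X$. It solves
\begin{equation}\label{fix}
w+Tw=L_0^{-1}F,\qquad T=L_0^{-1}b\,(\partial_t+\lambda),\qquad F=\tau e^{\psi-\lambda t}f,
\end{equation}
while $L_0^{-1}F=e^{\psi-\lambda t}G_0f$. Lemma \ref{XY} gives $\|T\|_{X\to X}\le C\eta(\tau)$, which is at most $1/2$ if $\tau_0$ is small. Thus $\|w\|_X\le2\|L_0^{-1}F\|_X\le C\|F\|$ and $\|w-L_0^{-1}F\|_X\le C\eta(\tau)\|F\|$. Restricting to $I$ finishes the proof.\qed

\section{Gaussian bounds and the Harnack inequality}\label{s4}
Throughout this section the coefficients are regular and satisfy H1)--H3). For a function $w$, a point $(t,x)$ and $r^2\le\tau_0$, set
$$N(w;t,x,r)^2=\frac1{r^2|B(x,r)|}\int_{t-r^2}^t\int_Mw(t',y)^2e^{-2d(x,y)/r}d\mu(y)\,dt' .$$
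Let $\rho_0=\rho(t,\cdot)$. Let $G_0$ and $p_0$ be the Green operator and the kernel of $\rho_0\partial_t+\A$, whose global solutions we call \emph{frozen}. Define
\begin{equation}\label{Pi}
\Pi w=\frac2{r^2}\int_{t-r^2}^{t-r^2/2}\int_Mp_0(t,x;t',y)\,w(t',y)\rho_0(y)\,d\mu(y)\,dt' .
\end{equation}
Theorem \ref{fixed} gives $|\Pi w|\le CN(w;t,x,r)$. Moreover $\Pi z=z(t,x)$ if $z$ is a frozen solution on $(t-r^2,t]$. The next lemma says that solutions of $Lu=0$ almost have this mean value property.

\begin{lem}\label{pt}
Global solutions of $Lu=0$ are continuous. If $u$ is a global solution on $[t-r^2,t]$ and $r^2\le\tau_0$, then
\begin{equation}\label{mv}
|u(t,x)|\le CN(u;t,x,r),\qquad|u(t,x)-\Pi u|\le C\Theta(r^2)N(u;t,x,r).
\end{equation}
There is a structural sequence $\eps_k\to0$ such that
\begin{equation}\label{cont}
|u(t,x)-u(t',x')|\le\eps_k\big(N(u;t,x,r)+N(u;t',x',r)\big)
\end{equation}
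if $0\le t'-t\le16^{-k}r^2/2$, $d(x,x')\le4^{-k}r/2$ and $u$ is a solution up to time $t'$. With time reversed, the same statements hold for $L^*$.
\end{lem}
{\sc Proof.} Put $r_k=4^{-k}r$, $I_k=(t-r_k^2,t]$, $\eta_k=\eta(r_k^2)$ and $N_k(w)=N(w;t,x,r_k)$. By (\ref{vol}), $N_{k+1}(w)\le CN_k(w)$ and $N_k(1)\le C$.

Let $z$ be a frozen solution on $I_i$. Apply Theorem \ref{fixed} around $(t,x)$ if $d(x,y)<r_i/2$, and also around $(t',y)$ otherwise. Together with (\ref{vol}) it gives
$$|z(t',y)-z(t,x)|\le C\Big(\frac{\sqrt{t-t'}+d(x,y)}{r_i}\Big)^\gamma e^{2d(x,y)/r_i}N_i(z)$$
for all $t'\in I_{i+1}$ and $y\in M$. Integrating, we find for $k\ge i$
\begin{equation}\label{fro}
|z(t,x)|+N_k(z)\le CN_i(z),\qquad N_k(z-z(t,x))\le C4^{-\gamma(k-i)}N_i(z).
\end{equation}

Let $\chi_k$ increase linearly from $0$ to $1$ on $[t-r_k^2,t-r_k^2/2]$ and be constant on either side. Then $z_k=G_0(\rho_0\chi_k'u)$ is a frozen solution on $I_{k+1}$, and $z_0(t,x)=\Pi u$. By (\ref{cut}),
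$$\chi_ku-z_k=(G-G_0)(\rho\chi_k'u)+G_0\big((\rho-\rho_0)\chi_k'u\big)\quad\mbox{on }I_k.$$
Proposition \ref{L2} with $\psi=-d(x,\cdot)/r_k$ gives $N_1(z_0)\le CN_0(u)$ and
$$N_{k+1}(u-z_k)\le C\eta_kN_k(u).$$
Consequently $\delta_k=z_{k+1}-z_k$ is a frozen solution on $I_{k+2}$ with $N_{k+2}(\delta_k)\le C\eta_kN_k(u)$. From the decomposition $u=(u-z_k)+z_0+\sum_{i<k}\delta_i$ and (\ref{fro}) we obtain
$$N_{k+1}(u)\le CN_0(u)+C\sum_{i\le k}\eta_iN_i(u).$$
Since $\sum_i\eta_i\le\Theta(r^2)$, the discrete Gronwall lemma shows that $N_k(u)\le CN_0(u)$ for all $k$.

Hence the number $\tilde u(t,x)=\Pi u+\sum_i\delta_i(t,x)$ is well defined and satisfies (\ref{mv}). The same decomposition and (\ref{fro}) give
$$N_{k+1}(u-\tilde u(t,x))\le C\Big(4^{-\gamma k}+\sum_{i\ge0}\eta(16^{-i})\min(1,4^{-\gamma(k-i)})\Big)N_0(u),$$
and the bracket tends to $0$. So $\tilde u(t,x)$ is the limit of the means of $u$ over shrinking backward cylinders. It does not depend on $r$, and $\tilde u=u$ a.e. by Lebesgue's differentiation theorem. For two points as in (\ref{cont}), both backward cylinders of radius $r_k$ contain $(t-r_k^2/2,t)\times B(x,r_k/2)$. Comparing the two values of $\tilde u$ with the mean of $u$ over this set proves (\ref{cont}), and hence continuity.

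We have used only (\ref{cut}), Theorem \ref{fixed} and Proposition \ref{L2}. All three are available for $L^*$.\qed

We denote by $N^*(v;s,y,r)$ and $\Pi^*v$ the time-reversed quantities. They involve the interval $(s,s+r^2)$ and the density frozen at time $s$.

\begin{prop}\label{ker}
There is a continuous function $p$ on $\{t>s\}$ such that
$$P(t,s)f(x)=\int_Mp(t,x;s,y)f(y)\rho(s,y)\,d\mu(y).$$
It satisfies (\ref{G}) with a structural constant.
\end{prop}
{\sc Proof.} \emph{Construction.} Fix $(t,x)$. By (\ref{mv}), the functional $f\mapsto Gf(t,x)$ is bounded on $L^2(J\times M)$ for each compact interval $J\subset(-\infty,t)$. Hence $Gf(t,x)=\iint vf$ for some non-negative $v\in L^2_{loc}(-\infty,t;H)$. Take $f=L(\chi Gh)=\chi h+\rho\chi'Gh$ with $\chi\in C_c^\infty(-\infty,t)$. Then $Gf(t,x)=0$ for every $h$, which means that $\chi v=-G^*(\rho\chi'v)$. So $v$ is a global solution of $L^*v=0$ on $(-\infty,t)$. We set $p(t,x;s,y)=v(s,y)$.

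Let $u=P(\cdot,s)f$ and let $\chi$ increase from $0$ to $1$ inside $(s,t)$. Since $\int\rho uv\,d\mu$ is constant,
$$u(t,x)=G(\rho\chi'u)(t,x)=\iint\chi'\rho uv=\int v(s,y)f(y)\rho(s,y)\,d\mu(y).$$
Thus $p$ is the kernel of $P$. It satisfies the Chapman--Kolmogorov identity for a.e. $y$, which by continuity is all that we need.

Apply (\ref{cont}) to $Gf$. It shows that $p(t',x';\cdot,\cdot)-p(t,x;\cdot,\cdot)$ is small in $L^2(J\times M)$ when $(t',x')$ is close to $(t,x)$. By (\ref{mv}) for $L^*$ this difference is also small locally uniformly. So $p$ is jointly continuous. On compact subsets of $\{0<t-s<\tau_0\}$ its modulus of continuity does not depend on the Lipschitz norms, by Proposition \ref{L2}.

\emph{Upper bound for short times.} Let $t-s=2r^2\le\tau_0$ and $J=(s,s+r^2)$. For $f$ supported in $J\times M$, (\ref{mv}) and Proposition \ref{L2} on $(s,t)$ give
\begin{equation}\label{Gf}
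|Gf(t,x)|\le CN(Gf;t,x,r)\le Cr|B(x,r)|^{-1/2}\|e^{-d(x,\cdot)/r}f\|_{L^2}.
\end{equation}
By duality, $\int_J\int v^2e^{2d(x,\cdot)/r}\le Cr^2/|B(x,r)|$. The triangle inequality and Lemma \ref{pt} for $L^*$ now yield
\begin{equation}\label{up}
p(t,x;s,y)\le CN^*(v;s,y,r)\le\frac{Ce^{-d(x,y)/r}}{|B(x,r)|^{1/2}|B(y,r)|^{1/2}} .
\end{equation}

\emph{Lower bound for short times.} Suppose also that $d(x,y)\le r$. Let $f$ be $r^{-2}$ times the indicator of $(s+r^2/2,s+r^2)\times B(y,r)$, and freeze $\rho$ at time $t$. Theorem \ref{fixed} gives $G_0f(t,x)\ge c$. Moreover
$$Gf(t,x)-G_0f(t,x)=\big(Gf(t,x)-\Pi Gf\big)+\Pi(Gf-G_0f).$$
By (\ref{mv}), (\ref{Gf}) and Proposition \ref{L2}, both terms are bounded by $C\Theta(2r^2)$. So $\iint vf=Gf(t,x)\ge c/2$ for small $r$.

Now freeze $\rho$ at time $s$. Since $v\ge0$, the time-reversed formula (\ref{Pi}) and the lower bound for the frozen kernel give $\Pi^*v\ge c|B(y,r)|^{-1}\iint vf$. By Lemma \ref{pt} and (\ref{up}), $|v(s,y)-\Pi^*v|\le C\Theta(r^2)/|B(y,r)|$. Hence there is a structural $\tau_1\le\tau_0$ such that
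\begin{equation}\label{low}
p(t,x;s,y)\ge\frac c{|B(y,r)|}\quad\mbox{if }t-s=2r^2\le\tau_1\mbox{ and }d(x,y)\le r .
\end{equation}

\emph{Chaining.} Let $\tau=t-s\le1$ and $d=d(x,y)$, and fix an integer $\nu_0\ge1/\tau_1$. Divide $[s,t]$ into $\nu\ge\nu_0$ intervals of length $2r^2=\tau/\nu$. On each of them, (\ref{up}) and (\ref{vol}) show that the kernel multiplied by $e^{d(\xi,\zeta)/(2r)}$ is at most $C/|B(\zeta,r)|$ and has integral at most $C$ in $\zeta$. Here $\xi,\zeta$ are its first and second space variables. Composing, we obtain
$$p(t,x;s,y)\le|B(y,\sqrt\tau)|^{-1}\exp\Big(C\nu-d\sqrt{\nu/(2\tau)}\Big).$$
The choice $\nu=\nu_0+\lfloor\eps d^2/\tau\rfloor$, with $\eps$ small, gives the upper bound in (\ref{G}).

For the lower bound take $\nu=\nu_0+\lceil18d^2/\tau\rceil$, so that $d/\nu\le r/3$. Restrict the intermediate integrations to balls of radius $r/3$ around equally spaced points of a minimizing geodesic from $y$ to $x$. Then (\ref{low}) and doubling give $p(t,x;s,y)\ge c^\nu/|B(y,\sqrt\tau)|$.\qed

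\begin{prop}\label{har}
Non-negative local solutions of $Lu=0$ in $Q$ satisfy (\ref{H}) with a structural constant. With time reversed, the same holds for $L^*u=0$.
\end{prop}
{\sc Proof.} In the case of $L^*$ we reverse time. Its propagator has kernel $p$ with the variables exchanged, so (\ref{G}) is available in both cases. We need a solution $\phi$ with $c\le\phi\le C$ in $Q$. For $L$ take $\phi=1$. For $L^*$ take the global solution equal to the indicator of $B(x_0,3r)$ at the initial time of $Q$. The quotients $U=u/\phi$ of local solutions form a vector space which contains the constants. Write $Z(t,y,R)=[t-R^2,t]\times\bar B(y,R)$. All cylinders below lie in $Q$.

We first show that there is a structural $K\ge3$ such that
\begin{equation}\label{wh}
U(t,x)\ge\frac c{|B(y,R)|}\int_{B(y,R)}U(s,\cdot)\,d\mu
\end{equation}
whenever $R^2/4\le t-s\le R^2$, $d(x,y)\le R$ and $U\ge0$ on $[s,t]\times\bar B(y,KR)$. Let $\bar u$ be the mean of $u(s,\cdot)$ on $B(y,R)$, and let $w$ be the global solution with $w(s)=u(s)1_{B(y,R)}$. By (\ref{G}), $w(t,x)\ge c\bar u$. Also, up to time $t$, we have $w\le\delta\phi$ at the points of $Q$ outside $B(y,(K-1)R)$, where $\delta=Ce^{-cK^2}\bar u$. The function $(w-\delta\phi-u)_+$ therefore vanishes at time $s$ and near the boundary of $B(y,KR)$. Using it as a test function and applying Gronwall's lemma, we see that it is zero. So $u(t,x)\ge(c-Ce^{-cK^2})\bar u$, and (\ref{wh}) follows for large $K$.

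Apply (\ref{wh}) with $s=t-R^2$ to $U-\inf U$ and to $\sup U-U$, the extrema being taken over $Z(t,y,KR)$. One of these two functions has mean at least half the oscillation. So the oscillation on $Z(t,y,R/2)$ is at most $1-c/2$ times that on $Z(t,y,KR)$. Iteration gives a structural $\gamma'>0$ with
\begin{equation}\label{hol}
\osc_{Z(t,y,\eps R)}U\le C\eps^{\gamma'}\osc_{Z(t,y,R)}U,\qquad0<\eps\le1 .
\end{equation}

Now let $U\ge0$, $Z(t,y,KR)\subset Q$, $s=t-R^2/2$ and $d(x,y)\le R$. On $Z(s,y,R/2)$ put $\ell(t',\xi)=R/2-\max(\sqrt{s-t'},d(\xi,y))$. Let $(t',\xi)$ maximize $\ell^DU$. We may assume that the maximum is positive, and we write $\ell$ for the value at this point. On $Z(t',\xi,\ell/2)$ we have $U\le2^DU(t',\xi)$. By (\ref{hol}), $U(t',\cdot)\ge U(t',\xi)/2$ on $B(\xi,\eps\ell)$ for a structural $\eps$. Inequality (\ref{wh}) between the times $t'$ and $t$, together with (\ref{vol}), gives $\ell^DU(t',\xi)\le CR^DU(t,x)$. By maximality, $U(s,y)\le CU(t,x)$.

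Finally take $(s,y)$ in the earlier and $(t,x)$ in the later cylinder of (\ref{H}). Join $y$ to $x$ in $B(x_0,r)$ by a path of length less than $2r$. Apply the last inequality $\nu=\lceil6K^2\rceil$ times along this path, with $R^2=2(t-s)/\nu$. Since $KR<r$, all the cylinders lie in $Q$, and we obtain (\ref{H}).\qed

Propositions \ref{ker} and \ref{har} together give our main result.

\begin{teo}\label{main}
Let $M$ satisfy volume doubling and the Poincar\'e inequality. Let $\rho$ and $A$ be regular and satisfy H1), H2) and H3). Then the heat kernel of (\ref{eq}) satisfies the Gaussian bounds (\ref{G}). The Harnack inequality (\ref{H}) holds for (\ref{eq}) and, with time reversed, for the adjoint equation. The constants depend only on $C_0,\Lambda,\omega_1$ and $\omega_2$.
\end{teo}
Note that (\ref{hol}) with $\phi=1$ is a uniform H\"older estimate for local solutions of (\ref{eq}).

\bigskip\noindent{\bf Examples.}\medskip

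1) {\it Evolving metrics.} Let $g(t)$ be Riemannian metrics, measurable in space and Lipschitz in time, with
\begin{equation}\label{met}
\Lambda^{-1}g_0\le g(t)\le\Lambda g_0,\qquad|g(t)-g(s)|_{g_0}\le\omega(|t-s|).
\end{equation}
In a $g_0$-orthonormal frame, $\partial_tu=\Delta_{g(t)}u$ is (\ref{eq}) with $\rho=\sqrt{\det g}$ and $A=\rho g^{-1}$. We can take $\omega_1=\omega_2$ to be a multiple of $\omega$, the factor depending on $\Lambda$ and $\dim M$. Condition (\ref{dini}) forces $\omega(h)=O(h^{1/4})$ as $h\to0$, so it implies H3). Hence (\ref{G}) and (\ref{H}) hold, with constants that involve neither $\partial_tg$ nor the curvature of $g(t)$. The Harnack inequality also holds for the conjugate heat equation $-\partial_tv=\Delta_gv+\frac12{\rm tr}_g(\partial_tg)\,v$.\medskip

2) {\it H\"older coefficients.} If $\omega_1$ and $\omega_2$ are multiples of $h^\alpha$ and $h^\beta$, then H3) means that $\alpha>0$ and $\alpha+\beta>1/2$. For $\alpha>1/2$ one may take $\beta=0$, so no continuity of $A$ enters the constants.

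\section{Optimality of the time regularity}\label{s5}
Neither example can be improved, even for smooth periodic coefficients on $\R^n$.

\begin{teo}\label{sharp}
Let $M=\R^n$, $n\ge1$. In each of the following two classes, neither the upper bound in (\ref{G}) nor (\ref{H}) holds with a uniform constant:
\begin{itemize}
\item[(a)] smooth metrics satisfying (\ref{met}) with $\Lambda=2$, where $\omega$ is any modulus for which (\ref{dini}) fails;
\item[(b)] smooth coefficients satisfying H1) and H2) with $\Lambda=2$, $\omega_1(h)=h^\alpha$ and $\omega_2(h)=h^\beta$, where $\alpha,\beta>0$ and $\alpha+\beta\le1/2$.
\end{itemize}
\end{teo}

In case (a) put $\omega_1=\omega_2=\omega$. In this section constants depend only on the moduli. We begin by selecting the frequencies.

\begin{lem}\label{sel}
There is $\kappa>0$ with the following property. For every integer $J\ge0$ there are finite sets $\Sigma$ of integers $j\ge J$, with $\sum_{j\in\Sigma}2^j\omega_1(4^{-j})\omega_2(4^{-j})$ arbitrarily large, such that
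\begin{equation}\label{geo}
2^{-(1-\kappa)(k-j)}\le\frac{\omega_i(4^{-k})}{\omega_i(4^{-j})}\le2^{-\kappa(k-j)}\qquad(j<k\mbox{ in }\Sigma,\ i=1,2).
\end{equation}
\end{lem}
{\sc Proof.} In case (b) take $\Sigma=\{J,\dots,J'\}$ with $J'$ large, and $\kappa=2\min(\alpha,\beta)$.

In case (a) put $e_j=2^{j/2}\omega(4^{-j})$, so that $\sum e_j^2=\infty$. Let all indices range over $\{J,\dots,J'\}$. Let $\Sigma$ be the set of $k$ such that $e_k\ge2^{-|k-l|/4}e_l$ for all $l$. Then (\ref{geo}) holds with $\kappa=1/4$. Given $j$, an index $k$ maximizing $2^{-|j-k|/4}e_k$ belongs to $\Sigma$ by the triangle inequality, and it satisfies $e_j\le2^{-|j-k|/4}e_k$. Hence $\sum_{j=J}^{J'}e_j^2\le C\sum_{k\in\Sigma}e_k^2$, and we let $J'\to\infty$.\qed

{\sc Proof of Theorem \ref{sharp}.} We construct coefficients $\rho(t,x)$ and $a(t,x)$ for $x\in\R$, with $a=1/\rho$ in case (a). In $\R^n$ we then use the metric $\rho(t,x_1)^2dx_1^2+dx_2^2+\dots+dx_n^2$ in case (a), and the matrix $A=a(t,x_1)I$ in case (b). For functions of $t$ and $x=x_1$ the equation is $\rho u_t=(au_x)_x$.

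Let $R$ be large. Choose $J$ so that $R\,\omega_2(4^{-j})\le2^j\omega_1(4^{-j})$ for $j\ge J$, and take $\Sigma$ from Lemma \ref{sel}. All sums below run over $\Sigma$. Put $m_j=\delta\omega_1(4^{-j})$ and $a_j=\delta\omega_2(4^{-j})$, where $\delta>0$ is determined by
$$\tfrac12\sum2^jm_ja_j=R .$$
By the lemma, $\delta$ can be made as small as we wish. With $\theta_j=2^jx+4^jt$, set
$$\Phi=x-Rt+\sum2^{-j}m_j\sin\theta_j,\qquad q=\sum a_j\cos\theta_j .$$
Denote by $\langle\cdot\rangle$ the mean over $0\le x\le2\pi$. Orthogonality gives $\langle(1+q)\Phi_t\rangle=0$ for every $t$. So there is a unique periodic function $W$ with
$$W_x=-(1+q)\Phi_t,\qquad\langle W\rangle=1 .$$

We estimate these functions. Suppose that $F=\sum F_j$ with $|F_j|+4^{-j}|\partial_tF_j|\le Cm_j$. By (\ref{geo}), $m_j$ decreases and $4^jm_j$ increases geometrically along $\Sigma$. Splitting the sum at $4^jh=1$ and using subadditivity, we get
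\begin{equation}\label{mod}
|F|\le C\delta,\qquad|F(t+h,x)-F(t,x)|\le C\sum m_j\min(1,4^jh)\le C\delta\omega_1(h).
\end{equation}
This applies to $\Phi_x-1$, and likewise to $q$ with $\omega_2$ in place of $\omega_1$.

It also applies to $W-1$. The primitives of the linear terms of $W_x$ have amplitudes $m_j$ and $R2^{-j}a_j\le m_j$. Consider a product $2^km_ka_l\cos\theta_k\cos\theta_l$ with $\max(k,l)=j$. Its non-constant part has space frequencies at least $2^{j-1}$ and time frequencies at most $2\cdot4^j$. The primitives of all these parts have total amplitude at most
$$Cm_j\sum_{l\le j}a_l+Ca_j\sum_{k\le j}2^{k-j}m_k\le Cm_j,$$
where we used both inequalities in (\ref{geo}).

Now define
$$\begin{array}{llll}
v=\sqrt{2W-1},&\rho=\Phi_x/v,&a=1/\rho&\mbox{in case (a)},\\[2pt]
v=W,&\rho=\Phi_x/v,&a=1/(1+q)&\mbox{in case (b)}.
\end{array}$$
For small $\delta$, (\ref{mod}) shows that the coefficients belong to the required class and that $v>0$. In case (a) we have $\Phi_x=1+q$. Hence, in both cases,
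$$\rho v=\Phi_x,\qquad av_x=-\Phi_t,\qquad\mbox{so that}\quad(\rho v)_t+(av_x)_x=0 .$$

Let $u$ be the smooth solution of $\rho u_t=(au_x)_x$ with $u(0,x)=x$ and with $u-x$ periodic. The function $w=au_x$ solves $(w/a)_t=(w_x/\rho)_x$ on the circle and is positive at $t=0$, so it stays positive. Thus $u$ increases in $x$, and the oscillation of $u-x$ at each time is at most $2\pi$. Furthermore $\langle\rho v\rangle=1$ and
$$\frac d{dt}\langle\rho v(u-x)\rangle=\langle av_x(u_x-1)\rangle-\langle av_xu_x\rangle=\langle\Phi_t\rangle=-R .$$
We conclude that
$$|u(t,x)-x+Rt|\le2\pi\qquad(t\ge0,\ x\in\R).$$

Since the coefficients are smooth and periodic, $u(1,0)=\int p(1,0;0,y)\,y_1\rho(0,y_1)\,dy$. The upper bound in (\ref{G}) would bound this integral independently of $R$, whereas $|u(1,0)|\ge R-2\pi$. Next, $u+R+1+2\pi$ is a non-negative solution in $(0,1)\times B(0,1)$. With $t_0=1$ and $r=1/2$, the supremum in (\ref{H}) is at least $R/2$ and the infimum is at most $1+4\pi$. As $R$ is arbitrary, the theorem follows.\qed

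\section{Extension to coefficients that are not Lipschitz in time}
If $\rho$ and $A$ satisfy only H1)--H3), the product $\rho\,\partial_tu$ has no classical meaning. Lemma \ref{XY} gives it one, and this determines a heat kernel.

\begin{teo}
Assume H1)--H3). Let $(\rho_i,A_i)$ be regular coefficients which satisfy H1) and H2) with the same data and converge a.e. to $(\rho,A)$; mollifications in time are an example. Then their kernels $p_i$ converge locally uniformly on $\{0<t-s\le1\}$. The limit does not depend on the approximating sequence. It is continuous and satisfies (\ref{G}) and the Chapman--Kolmogorov identity.
\end{teo}
{\sc Proof.} By equicontinuity in time, $\rho_i(t,\cdot)\to\rho(t,\cdot)$ a.e. for every $t$. Fix an interval $I$ of length $\tau_0$ and $f\in L^2(I\times M)$. We use the notation of the proof of Proposition \ref{L2}, with $\psi=0$. The functions $w_i=e^{-\lambda t}G_if$ are bounded in $X$, so a subsequence converges weakly in $E$ to some $w\in X$.

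Test the equation of $w_i$ with $S_j\phi$, where $\phi\in L^2(\R;V)$. The term containing $b_i\partial_tw_i$ equals $\sum_k\langle S_k\partial_tw_i,b_iS_j\phi\rangle$. Each summand converges, since its first factor converges weakly and its second strongly. By (\ref{far}) the tails are small uniformly in $i$. The other terms converge for the same weak--strong reason. Hence $w$ solves (\ref{fix}) for the coefficients $(\rho,A)$.

Lemma \ref{XY} does not require regular coefficients. So $\|T\|\le1/2$ for the limit as well, and (\ref{fix}) has only one solution in $X$. Therefore the whole sequence $G_if$ converges weakly in $L^2(I\times M)$, to a limit determined by $\rho$, $A$ and $f$.

By the proof of Proposition \ref{ker}, the $p_i$ are locally bounded and equicontinuous on $\{0<t-s<\tau_0\}$. As they are the kernels of the $G_i$, all their locally uniform subsequential limits coincide there. The Chapman--Kolmogorov identity and the uniform bounds (\ref{G}) extend the convergence to $0<t-s\le1$, and both pass to the limit.\qed

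In particular, a family of metrics satisfying (\ref{met}) and (\ref{dini}) has a canonical heat kernel with two-sided Gaussian bounds, even if it is nowhere differentiable in time.

\begin{thebibliography}{99}
\bibitem{ADLO} {\sc W. Arendt, D. Dier, H. Laasri, E. M. Ouhabaz}, Maximal regularity for evolution equations governed by non-autonomous forms, {\em Adv. Differential Equations} {\bf 19} (2014); arXiv:1303.1166.
\bibitem{Ar} {\sc D. G. Aronson}, Bounds for the fundamental solution of a parabolic equation, {\em Bull. Amer. Math. Soc.} {\bf 73} (1967), 890--896.
\bibitem{AE} {\sc P. Auscher, M. Egert}, On non-autonomous maximal regularity for elliptic operators in divergence form, {\em Arch. Math.} {\bf 107} (2016), 271--284.
\bibitem{BY} {\sc R. Buzano, L. Yudowitz}, Gaussian upper bounds for the heat kernel on evolving manifolds, arXiv:2007.07112.
\bibitem{CTY} {\sc A. Chau, L.-F. Tam, C. Yu}, Pseudolocality for the Ricci flow and applications, {\em Canad. J. Math.} {\bf 63} (2011), 55--85.
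\bibitem{CS} {\sc G. Chen, M. Safonov}, On second order elliptic and parabolic equations of mixed type, {\em J. Funct. Anal.} {\bf 272} (2017); arXiv:1401.0351.
\bibitem{Da} {\sc E. B. Davies}, Explicit constants for Gaussian upper bounds on heat kernels, {\em Amer. J. Math.} {\bf 109} (1987), 319--333.
\bibitem{DHZ} {\sc A. Dembo, R. Huang, T. Zheng}, Random walks among time increasing conductances: heat kernel estimates, {\em Probab. Theory Related Fields} {\bf 175} (2019); arXiv:1705.07534.
\bibitem{DZ} {\sc D. Dier, R. Zacher}, Non-autonomous maximal regularity in Hilbert spaces, {\em J. Evol. Equ.} {\bf 17} (2017); arXiv:1601.05213.
\bibitem{FS} {\sc E. B. Fabes, D. W. Stroock}, A new proof of Moser's parabolic Harnack inequality using the old ideas of Nash, {\em Arch. Rational Mech. Anal.} {\bf 96} (1986), 327--338.
\bibitem{Gr} {\sc A. Grigor'yan}, The heat equation on noncompact Riemannian manifolds, {\em Mat. Sb.} {\bf 182} (1991), 55--87.
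\bibitem{HK} {\sc R. Huang, T. Kumagai}, Stability and instability of Gaussian heat kernel estimates for random walks among time-dependent conductances, {\em Electron. Commun. Probab.} {\bf 21} (2016); arXiv:1506.02193.
\bibitem{Ka} {\sc S. Kaplan}, Abstract boundary value problems for linear parabolic equations, {\em Ann. Scuola Norm. Sup. Pisa} {\bf 20} (1966), 395--419.
\bibitem{KS} {\sc E. Kopfer, K.-T. Sturm}, Heat flow on time-dependent metric measure spaces and super-Ricci flows, {\em Comm. Pure Appl. Math.} {\bf 71} (2018); arXiv:1611.02570.
\bibitem{LS} {\sc J. Lierl, L. Saloff-Coste}, Parabolic Harnack inequality for time-dependent non-symmetric Dirichlet forms, arXiv:1205.6493.
\bibitem{Mo} {\sc J. Moser}, A Harnack inequality for parabolic differential equations, {\em Comm. Pure Appl. Math.} {\bf 17} (1964), 101--134.
\bibitem{OS} {\sc E. M. Ouhabaz, C. Spina}, Maximal regularity for non-autonomous Schr\"odinger type equations, {\em J. Differential Equations} {\bf 248} (2010), 1668--1683.
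\bibitem{SC} {\sc L. Saloff-Coste}, A note on Poincar\'e, Sobolev, and Harnack inequalities, {\em Internat. Math. Res. Notices} (1992), 27--38.
\bibitem{St2} {\sc K.-T. Sturm}, Analysis on local Dirichlet spaces II. Upper Gaussian estimates for the fundamental solutions of parabolic equations, {\em Osaka J. Math.} {\bf 32} (1995), 275--312.
\bibitem{St3} {\sc K.-T. Sturm}, Analysis on local Dirichlet spaces III. The parabolic Harnack inequality, {\em J. Math. Pures Appl.} {\bf 75} (1996), 273--297.
\end{thebibliography}
\end{document}
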